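\documentclass[reqno,oneside]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{defilemm}[theo]{Definition and Lemma}
\newtheorem{conv}[theo]{Convention}
\newtheorem{syno}[theo]{Synopsis}
\newtheorem{exam}[theo]{Example}

\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}\newcommand{\A}{\mathbf A}\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\DM}{\mathrm{DM}}\newcommand{\DTM}{\mathrm{DTM}}
\newcommand{\DTMr}{\mathrm{DTM}_{\mathrm r}}\newcommand{\MTM}{\mathrm{MTM}}
\newcommand{\Mod}{\mathrm{Mod}}\newcommand{\grMod}{\mathrm{grMod}}
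\newcommand{\TL}{\mathrm{TL}}\newcommand{\red}{\mathrm r}\newcommand{\spl}{\mathrm{sp}}
\newcommand{\B}{\mathrm B}\newcommand{\an}{\mathrm{an}}\newcommand{\HH}{\mathrm H}
\newcommand{\gr}{\mathrm{gr}}\newcommand{\ch}{\mathrm{ch}}\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pt}{\mathrm{pt}}\newcommand{\IC}{\mathrm{IC}}
\newcommand{\bK}{\mathbf K}\newcommand{\bE}{\mathbf E}\newcommand{\V}{\mathbb V}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\uv}{{\underline v}}\newcommand{\uw}{{\underline w}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\uHom}{\underline{\Hom}}\newcommand{\uEnd}{\underline{\End}}

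\begin{document}

\title{Motivic Koszul Duality over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the category of stratified Tate motives, with integral coefficients and over any base, on the flag variety of an arbitrary Kac--Moody group. It is a category of modules over an algebra built from the topological $K$-theory of the Langlands dual flag variety, which the Chern character turns into a mixed Tate motive over $\Z$. Graded and ungraded Koszul duality are the reduction and the Betti realization of this equivalence. As an application, we answer the question of Eberhardt--Scholbach whether Tate motives on a flag variety can be recovered from reduced ones. For finite and affine flag varieties over $\Spec\Z$, they can if and only if all primes below the Coxeter number are invertible in the coefficient ring.
\end{abstract}

\maketitle
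\tableofcontents

\section{Introduction}

\subsection{Motivation}
Representation theory uses several kinds of Bruhat-constructible sheaves on a flag variety $X=G/B$: sheaves on $X(\C)$, $\ell$-adic sheaves with their Galois action, and graded or ``mixed'' modular sheaves. They have a common source, the category $\DTM(X)$ of stratified Tate motives with integral coefficients on $X$ over $\Spec\Z$.

Eberhardt--Scholbach \cite{ES} obtain the graded category, over a base $S$ and with coefficients in a ring $\Lambda$, as the \emph{reduction}
\[\DTMr(X)=\DTM(X)\otimes_{\DTM(S)}\grMod_\Lambda ,\]
and they describe it in terms of parity sheaves. Reduction discards the motivic cohomology of $S$. To understand what is lost, they ask in \cite[\S1.6.1]{ES} whether there is an equivalence
\begin{equation}\label{eq:question}
\DTM(X)\cong\DTMr(X)\otimes_{\grMod_\Lambda}\DTM(S),
\end{equation}
both for finite and for affine flag varieties.

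In this paper we compute the unreduced category $\DTM(X)$ itself, for all Kac--Moody groups, all $S$ and all $\Lambda$. The arithmetic of $X$ turns out to be governed by the homotopy theory of the Langlands dual complex flag variety $X^\vee$.

\subsection{$K$-theory as a Tate motive}
Let $Z$ be a finite CW complex with cells in even dimensions only. In Section~\ref{sec:lattices} we attach to $Z$ a Tate motive $\bK(Z)$ over $\Spec\Z$. Rationally it is the split motive $\bigoplus_n\HH^{2n}(Z,\Q)\otimes\Q(n)$, and its Betti lattice is the image of $K^0(Z)$ under the Chern character. Attaching maps of cells thus become extensions of Tate motives. For example, the Hopf map in $\C\PP^2$ becomes the Kummer extension of $-1$.

For a word $\uw$ in the simple reflections, let $Z_\uw\to X^\vee$ be the Bott--Samelson variety. The groups
\[\Hom_{K^0(X^\vee)}\big(K^0(Z_\uv),K^0(Z_\uw)\big)\]
are in the same way the Betti realizations of Tate motives $\bE(\uv,\uw)$. They form a category $\bE$ enriched in $\DTM(\Spec\Z)$.

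\subsection{Motivic Koszul duality}
Our main result identifies $\bE$ with a category of motives on $X$.

\begin{theo}[Theorem~\ref{thm:main}]\label{intro:A}
Let $X$ be the flag variety of a Kac--Moody group over $\Z$. The category $\DTM(X)$ is generated by tilting motives $\cT_\uw$ for which there are isomorphisms of Tate motives
\[\uHom(\cT_\uv,\cT_\uw)\cong\bE(\uv,\uw),\]
compatible with composition. Consequently, for every base $S$ and coefficient ring $\Lambda$,
\[\DTM(X_S)_\Lambda\cong\Mod_{\bE}\big(\DTM(S)_\Lambda\big).\]
\end{theo}

No prime has to be inverted, and the Cartan matrix need not be symmetrizable. The reduction of this equivalence is graded Koszul duality, and its Betti realization is ungraded Koszul duality. Its \'etale realization says that $\mathrm{Gal}(\overline\Q/\Q)$ acts on morphisms of tilting sheaves by Adams operations; see Corollary~\ref{cor:special}.

\subsection{Unreducing reduced motives}
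Theorem~\ref{intro:A} turns \eqref{eq:question} into a question about the first Steenrod power on $X^\vee$. Let $\Pi$ be the set of primes $p$ such that $x^p\ne0$ for some $x\in\HH^2(X^\vee,\F_p)$.

\begin{theo}[Theorem~\ref{thm:criterion}, Propositions~\ref{prop:partial} and~\ref{prop:coxeter}]\label{intro:B}\hfill
\begin{enumerate}
\item If all primes in $\Pi$ are invertible in $\Lambda$, there is a $\DTM(S)$-linear equivalence \eqref{eq:question} over every base $S$. The same then holds for the partial flag varieties of finite-type parabolic subgroups, such as affine Grassmannians.
\item If some prime in $\Pi$ is not invertible in $\Lambda$ and $S=\Spec\Z$, there is no such equivalence for $X$.
\item If $X$ is the flag variety or the affine flag variety of a split simple simply connected group with Coxeter number $h$, then $\Pi$ is the set of primes $p<h$.
\end{enumerate}
\end{theo}

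So the answer to the question is positive over $\Z[1/(h-1)!]$ and over no smaller subring of $\Q$. It is negative already for $\SL_3$ with $\F_2$-coefficients. In the affine case, the positive range $p\ge h$ is the range of the Finkelberg--Mirkovi\'c conjecture, which motivated the question. With rational coefficients the answer is positive for every Kac--Moody group.

\subsection{Comparison with earlier work}
Graded Koszul duality is due to Beilinson--Ginzburg--Soergel \cite{BGS} in finite type and to Bezrukavnikov--Yun \cite{BY} for Kac--Moody groups. Modular versions were proved by Achar--Riche \cite{AR} and, in characteristic different from $2$, by Achar--Makisumi--Riche--Williamson \cite{AMRW}. The appearance of $K$-theory in the ungraded duality was discovered by Eberhardt \cite{Ebe}. Building on \cite{BR,Tay}, Eberhardt--Eteve \cite{EE} proved an integral monoidal duality between monodromic Betti sheaves and reduced equivariant $K$-motives. For reductive groups, Eteve \cite[Lemma~3.8.14]{Ete} identified the Frobenius action on the monodromic Hecke category with an Adams operation. For unreduced integral motives, the closest result we know is the Satake equivalence of Cass--van den Hove--Scholbach \cite{CHS}, which describes the abelian category of spherical objects.

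The equivalence \eqref{eq:question} yields a degrading realization functor on $\DTMr(X)$. With field coefficients and under assumptions on the characteristic, such functors were constructed in \cite{AR} and, for affine flag varieties, in \cite{Ric}. The Finkelberg--Mirkovi\'c conjecture itself is treated by other methods in \cite{BR2}.

Our proof follows the plan of Soergel \cite{Soe}, in the geometric form of \cite{BY,BR,Tay,EE}: wall-crossing functors, a Whittaker functor $\V$, and a Struktursatz. We give all of these arguments rather than quoting those dualities. Two further ideas make them work for motives. First, morphisms between tilting motives lie in an ordinary category, which we describe by Galois-stable lattices. Second, we do not identify the motive $\V(T_\uw)$ of a Bott--Samelson tilting object $T_\uw$. We show only that it is locally free of rank one over $\bK(Z_\uw)$, in the sense of its Betti realization, and then twist $T_\uw$ to remove the discrepancy. Reduced motives show that the twist is harmless.

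\subsection{Further directions}
Because of this twist, we make no claim about convolution. It would be interesting to compute $\V(T_\uw)$, which we expect to involve beta integrals, and to deduce a monoidal version of Theorem~\ref{intro:A}.

\section{Recollections}

In this section we fix notation for motives and flag varieties, and state the facts on monodromy and Soergel modules that we use.

\subsection{Motivic sheaves}

\begin{conv}
Base schemes $S$ and coefficient rings $\Lambda$ are as in \cite[\S2.2]{ES}, and so are the stable $\infty$-categories $\DM$ and $\DTM$. Unless indicated otherwise, $S=\Spec\Z$ and $\Lambda=\Z$, and we write $\DTM(\Z)$ for $\DTM(\Spec\Z)$. ``Generated'' means generated under colimits, shifts and Tate twists. We write $C_c(Z,F)$ for the $!$-pushforward of $F$ to $S$.
\end{conv}

The Betti realization $F\mapsto F_\B$ takes values in sheaves on $Z^\an=Z(\C)$. It preserves colimits and commutes with $\otimes$, $f^*$ and $f_!$ \cite{Ayo2}, \cite[\S2.1.2]{CHS}. We fix an isomorphism $\Z(1)_\B\cong\Z$.

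By \cite[\S2.4]{ES}, $\DTM(S)$ is the category of modules over a commutative algebra $A\in\grMod_\Lambda$ with $A_0=\Lambda$ and $A_r=0$ for $r<0$. The unit and the augmentation of $A$ give symmetric monoidal functors
\[\grMod_\Lambda\xrightarrow{\ \spl\ }\DTM(S)\xrightarrow{\ \red\ }\grMod_\Lambda\]
with $\spl(\Lambda\langle n\rangle)=\Lambda(n)$ and $\red\circ\spl=\mathrm{id}$. The functor $\spl$ is the one used in \eqref{eq:question}. A presentable $\DTM(S)$-module has mapping objects $\uHom(F,F')\in\DTM(S)$. For compact $F$ they commute with reduction \cite[\S3.1]{ES}.

We use Morita theory in the following form. Let a $\DTM(S)$-module be generated by a countable family of compact objects, and let $\cC$ be the enriched category on this family. Then the module is equivalent to the category $\Mod_\cC(\DTM(S))$ of right $\cC$-modules, and this description is compatible with extension of scalars. For finite families see \cite[4.8.5.8, 4.8.4.6]{HA}; the general case follows by passing to the colimit.

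\subsection{Flag varieties}
Fix a generalized Cartan matrix with Weyl group $W$. We choose a root datum, with torus $T$ and cocharacter lattice $Y$, such that the simple roots $\alpha_s$ are part of a basis of $Y^*$ and the simple coroots $\alpha_s^\vee$ are part of a basis of $Y$. The flag variety does not depend on this choice. Choose $\rho\in Y^*$ with $\langle\rho,\alpha_s^\vee\rangle=1$ for all $s$; its stabilizer in $W$ is trivial. Choose $\varpi_s\in Y$ with $\langle\alpha_s,\varpi_s\rangle=1$.

\begin{syno}\label{syn:flag}
The flag variety $X$ is an ind-projective ind-scheme over $\Z$ with the following properties; see \cite{Mat,Kum}, and \cite{Fal} for loop groups.
\begin{enumerate}
\item It is stratified by cells $\iota_w\colon X_w\cong\A^{\ell(w)}\to X$ for $w\in W$. For a set $J$ of simple reflections with $W_J$ finite, there is a smooth proper map $\pi_J\colon X\to X_J$. The cells of $X_J$ are indexed by the minimal representatives $x$ of $W/W_J$, and $X_{xy}$ is a trivial $\A^{\ell(y)}$-bundle over the cell of $x$ for $y\in W_J$. For $J=\{s\}$ we get a $\PP^1$-bundle $\pi_s$.
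\item For each $s$, the group $H=\SL_2$ acts on $X$, with $\mathrm{diag}(z,z^{-1})$ acting as $\alpha_s^\vee(z)$. The torus $T$ normalizes this action and scales the upper right entry by $\alpha_s$. The cells are stable under $T$ and under the upper triangular subgroup $B_H\subset H$. If $sw>w$, the action map
\[k\colon O=H\times^{B_H}X_w\longrightarrow X\]
is an immersion with image $X_w\cup X_{sw}$. We write $g\colon O\to H/B_H=\PP^1$ for the projection. The same holds on $X_J$, except that some cells are $H$-stable instead of belonging to such a pair.
\item There is a map $X\to\PP(V_\rho)$, equivariant for all these actions, where $V_\rho$ is the $\Z$-form of the integrable module generated by a vector $v_\rho$ of highest weight $\rho$. It sends the point $X_e$ to the line of $v_\rho$.
\end{enumerate}
\end{syno}

Put $\Delta_w=\iota_{w!}\Z[\ell(w)]$ and $\nabla_w=\iota_{w*}\Z[\ell(w)]$. The functors $\pi_s^*\pi_{s*}$ preserve the category generated by the $\Delta_w$ and the category generated by the $\nabla_w$. By induction on the length, both categories are generated by the motives $b_*\Z$ of the Bott--Samelson maps $b$. So the stratification is Whitney--Tate, cf.~\cite{SW}. We abbreviate $\DTM(X,X^+)$ to $\DTM(X)$. All this, and the next lemma, applies to $X_J$ as well.

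\begin{lemm}\label{lem:basechange}
For compact $F,F'\in\DTM(X_S)_\Lambda$, the object $\uHom(F,F')$ is compact. Its formation commutes with change of $S$ and $\Lambda$ and, for $S$ smooth over $\Z$, with Betti realization. In particular, these functors preserve the $\Delta_w$ and $\nabla_w$, and
\[\DTM(X_S)_\Lambda=\DTM(X)\otimes_{\DTM(\Z)}\DTM(S)_\Lambda .\]
\end{lemm}

\begin{proof}
We may assume $F'=b_*\Lambda$. The source of $b$ is smooth and proper over $S$. Hence $\uHom(F,F')$ is, up to twist and shift, the dual of the compact Tate motive $C_c(X_S,F\otimes b_!\Lambda)$. This expression commutes with the functors in question.
\end{proof}

\subsection{Monodromy}
Let a complex torus $T'$ act on a variety. A complex of sheaves $F$ is \emph{monodromic} if its pullback along the action map is locally constant in the $T'$-direction. It then carries Verdier's monodromy action $\mu_F\colon\Z[X_*(T')]\to\End(F)$ \cite{Ver}. This action commutes with all morphisms. It is compatible with $\boxtimes$, with homomorphisms of tori, and with $f^*$ and $f_!$ for equivariant maps $f$. For $T'=T$ we write $R=\Z[Y]$, with basis $e^\lambda$.

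\subsection{Soergel modules}
Let $X^\vee$ be the complex flag variety of the dual root datum. Each $\lambda\in Y$ gives a line bundle $L_\lambda$ on $X^\vee$, and the classes $c_1(L_\lambda)$ span $\HH^2(X^\vee,\Z)$. For a word $\uw=(s_1,\dots,s_n)$, let $b_\uw\colon Z_\uw\to X^\vee$ be the Bott--Samelson variety. Let $S^1$ act through the cocharacter $\rho$ of the dual torus. The projective bundle theorem gives
\begin{equation}\label{eq:KBS}
\widetilde K_\uw:=K^0_{S^1}(Z_\uw)=R\otimes_{R^{s_n}}\cdots R\otimes_{R^{s_1}}\Z[u^{\pm1}].
\end{equation}
Here $e^\lambda$ acts on $\Z[u^{\pm1}]$ by $u^{\langle\rho,\lambda\rangle}$, and $e^\lambda$ in the leftmost factor is the class of $b_\uw^*L_\lambda$. Setting $u=1$ gives $K_\uw:=K^0(Z_\uw)$. We put $H_\uw=\HH^*(Z_\uw,\Z)$; this ring is generated by the Chern classes of the line bundles coming from the factors $R$.

The Chern character identifies $K_\uw\otimes\Q$ with $H_\uw\otimes\Q$. A map from a $K_\uv\otimes\Q$-module to a $K_\uw\otimes\Q$-module is called \emph{$X^\vee$-linear} if it commutes with $\HH^*(X^\vee,\Q)$, or equivalently with $K^0(X^\vee)$. In this condition $X^\vee$ may be replaced by any finite union $X'$ of Schubert varieties containing the images of $b_\uv$ and $b_\uw$.

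Let $n_\uw(x)$ be the number of subwords of $\uw$ with product $x$. We need Soergel's Erweiterungssatz in the form proved by Achar--Rider, following Ginzburg.

\begin{theo}[{\cite[\S4]{ARi}}]\label{thm:erw}
For every field $\Bbbk$, taking cohomology gives an isomorphism
\[\Hom^\bullet(b_{\uv*}\Bbbk,b_{\uw*}\Bbbk)\cong\Hom_{\HH^*(X^\vee,\Bbbk)}(H_\uv\otimes\Bbbk,H_\uw\otimes\Bbbk).\]
\end{theo}

By parity vanishing, the left side has dimension $d(\uv,\uw)=\sum_xn_\uv(x)n_\uw(x)$, independently of $\Bbbk$.

\section{Tate lattices}\label{sec:lattices}

In this section we describe the Tate motives over $\Z$ that will occur as morphisms between tilting objects, and we construct $\bK$ and $\bE$.

\subsection{Definition and first properties}

\begin{defi}
A \emph{Tate lattice} is an object of $\DTM(\Z)$ that is an iterated extension of finitely many $\Z(n)$. It is \emph{effective} if all these $n$ are nonnegative. Tate lattices form a full subcategory $\TL$, closed under tensor products and duals.
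\end{defi}

\begin{lemm}\label{lem:reduction}
Let $M\in\DTM(\Z)$ be compact.
\begin{enumerate}
\item If $\red M=0$, then $M=0$. If $\red M$ is a free graded abelian group in cohomological degree $0$, then $M\in\TL$.
\item A Tate lattice has a functorial descending filtration $F^nM$ with $\gr^nM$ a sum of copies of $\Z(n)$. There is a natural monoidal isomorphism $\red M\cong\gr M_\B$.
\end{enumerate}
\end{lemm}

\begin{proof}
As a compact graded $A$-module, $M$ vanishes in sufficiently low graded degrees. Its lowest nonzero component $M_r$ is also the lowest component of $\red M$. The cone of $A\otimes M_r\to M$ is compact, and its reduction is $\red M$ with that component removed. Induction proves (1) and constructs the filtration in (2). Since $\Hom(\Z(a),\Z(b)[i])=0$ for $b<a$ and all $i$, the filtration is functorial and multiplicative. Thus $\red M=\bigoplus_n\red(\gr^nM)=\gr M_\B$.
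\end{proof}

Let $\Gamma=\mathrm{Gal}(\overline\Q/\Q)$. For $M\in\TL$ and $m\geq1$, \'etale realization over $\Q$ makes $M_\B/m$ a $\Gamma$-module.

\begin{lemm}\label{lem:BL}
Let $M\in\TL$. The groups $\Hom(\Z,M[i])$ and $\Hom(\Z,M/m[i])$ vanish for $i<0$. The map
\[\Hom(\Z,M/m)\longrightarrow(M_\B/m)^\Gamma\]
is injective, and it is bijective if $M$ is effective.
\end{lemm}

\begin{proof}
Let $n\ge0$. By the Beilinson--Lichtenbaum conjecture, proved by Voevodsky \cite{Voe}, the map $\HH^i(\Q,\Z/m(n))\to\HH^i(\Gamma,\mu_m^{\otimes n})$ is bijective for $i\le n$ and injective for $i=n+1$. By the same theorem and \cite{GL}, the motivic cohomology of finite fields with finite coefficients vanishes in negative degrees. The localization sequence \cite{Lev2,Spi} now shows that
\[\HH^i(\Spec\Z,\Z/m(n))\longrightarrow\HH^i(\Gamma,\mu_m^{\otimes n})\]
is bijective for $i\le0$ and injective for $i=1$. For $n<0$ the source is zero. The assertions on $M/m$ follow by d\'evissage.

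In particular, $\HH^i(\Spec\Z,\Z(n))$ is torsion-free for $i\le0$. For $i<0$ it vanishes rationally by Borel's theorem, so it vanishes.
\end{proof}

Therefore $\TL$ has discrete mapping spaces: it is an ordinary symmetric monoidal category. An $\infty$-category enriched in $\DTM(\Z)$ whose mapping objects are Tate lattices is the same thing as an ordinary $\TL$-enriched category.

\subsection{Galois-stable lattices}
Let $\MTM(\Z)_\Q$ be the abelian category of rational mixed Tate motives over $\Z$ \cite{Lev1}. Betti realization is exact and faithful on it. Clearing denominators in extension classes shows that each of its objects $V$ has the form $M_\Q$ with $M\in\TL$. In particular, $\Gamma$ acts on $V_\B\otimes\Q_\ell$.

\begin{prop}\label{prop:lattices}
The functor $M\mapsto(M_\Q,M_\B)$ is a symmetric monoidal equivalence from $\TL$ to the category of pairs $(V,L)$, where $V\in\MTM(\Z)_\Q$ and $L\subset V_\B$ is a lattice such that $L\otimes\Z_\ell$ is $\Gamma$-stable for all primes $\ell$.
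\end{prop}

\begin{proof}
The group $\Hom(\Z,M)$ is torsion-free by Lemma~\ref{lem:BL}, and its rationalization is $\Hom(\Q,M_\Q)$. The same lemma shows that $\Hom(\Z,M)/m\to M_\B/m$ is injective. So a rational morphism is integral if its Betti realization is. By duality the functor is fully faithful.

We show that $(V,L)$ is in the essential image, by induction on the rank. After a twist, $V$ is an extension of objects $\Q(n)$ with $n\ge0$, and there is a surjection $V\to\Q$ mapping $L$ onto $\Z$. Its kernel $(V',L')$ comes from an effective $M'\in\TL$. Choose $l\in L$ mapping to $1$. As $\Ext^1(\Z,M')\otimes\Q=\Ext^1(\Q,V')$, there is an extension
\[M'\longrightarrow N\xrightarrow{\ \pi\ }\Z\]
with $N_\Q=V$ and $N_\B=L'+\Z ml$ for a sufficiently divisible $m$.

For $\sigma\in\Gamma$ we have $\sigma l-l\in L'\otimes\widehat\Z$. Hence the class of $ml$ in $N_\B/m$ is $\Gamma$-invariant. By Lemma~\ref{lem:BL} it comes from a map $v\colon\Z\to N/m$. The difference of the canonical map $N\to N/m$ and $v\circ\pi$ has zero image in $\Hom(N,\Z/m)$, so it lifts to $f\colon N\to M'/m$. Since $\Hom(M',\Z/m[-1])=0$, the restriction of $f$ to $M'$ is the canonical map. The fiber of $f$ is therefore an extension of $\Z$ by $M'$. It is a Tate lattice corresponding to $(V,mL)\cong(V,L)$.
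\end{proof}

We regard a graded $\Q$-vector space $\bigoplus V_n$ as the \emph{split} motive $\bigoplus V_n\otimes\Q(n)$. An element $\sigma\in\Gamma$ acts on $V_n\otimes\Q_\ell$ by $\chi_\ell(\sigma)^n$, where $\chi_\ell$ is the cyclotomic character. For a graded lattice $L$, the motive $\spl(L)$ corresponds to $(L\otimes\Q,L)$.

\subsection{$K$-theory}

\begin{defilemm}
Let $Z$ be a finite CW complex with only even cells. The pair
\[\Big(\bigoplus_n\HH^{2n}(Z,\Q)\otimes\Q(n),\ \ch K^0(Z)\Big)\]
defines a commutative algebra $\bK(Z)\in\TL$, with $\red\bK(Z)=\HH^*(Z,\Z)$. An element $\sigma\in\Gamma$ acts on $K^0(Z)\otimes\Z_\ell$ by the Adams operation $\psi^{\chi_\ell(\sigma)}$.
\end{defilemm}

\begin{proof}
The operation $\psi^k$ preserves $K^0(Z)$ and acts on $\HH^{2n}$ by $k^n$. The positive integers prime to $\ell$ are dense in $\Z_\ell^\times$, so Proposition~\ref{prop:lattices} applies. The Atiyah--Hirzebruch spectral sequence degenerates, so $\gr K^0(Z)=\HH^*(Z,\Z)$.
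\end{proof}

\begin{exam}
The extension classes in $\bK(Z)$ are a motivic form of Adams' $e$-invariant \cite{Ada}. The reduced $K$-theory of $\C\PP^2$ has basis $x+x^2/2$, $x^2$. It gives the nonzero element of $\Ext^1(\Z(1),\Z(2))=\Z^\times$.
\end{exam}

\begin{defi}
Put $\bK_\uw=\bK(Z_\uw)$. Let $\bE(\uv,\uw)$ be the Tate lattice given by the graded space of $X^\vee$-linear maps $H_\uv\otimes\Q\to H_\uw\otimes\Q$ and the lattice of those maps that send $K_\uv$ to $K_\uw$. Composition makes $\bE$ a $\TL$-enriched category, whose objects are the words.
\end{defi}

\begin{lemm}\label{lem:redE}
We have $\red\bE(\uv,\uw)=\Hom_{\HH^*(X^\vee,\Z)}(H_\uv,H_\uw)$. The right side commutes with extension of scalars.
\end{lemm}

\begin{proof}
The lattice $\bE(\uv,\uw)_\B$ is the kernel of the filtered map
\[\phi\colon\Hom(K_\uv,K_\uw)\to\Hom(K^0(X')\otimes K_\uv,K_\uw),\qquad\phi(f)(z\otimes x)=f(zx)-zf(x).\]
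The map $\gr\phi$ is its analogue in cohomology. By Theorem~\ref{thm:erw}, $\gr\phi$ has the same rank over every field. So its image is saturated and its kernel commutes with extension of scalars.

It remains to lift elements of $\ker\gr\phi$ to $\ker\phi$. Let $f\in F^n$ be such that $\phi(f)$ has leading term in degree $j>n$. The Chern character identifies $\phi_\Q$ with $(\gr\phi)_\Q$. Hence this leading term lies in the rational image of $\gr\phi$, and thus in the image. We can remove it by changing $f$ by an element of $F^j$. After finitely many steps $\phi(f)=0$.
\end{proof}

\section{Tilting motives}

In this section we construct tilting motives on $X$ and a motivic version of Soergel's functor $\V$. Both constructions use only $f^*$, $f_!$ and tensor products with fixed kernels. They are therefore $\DTM(\Z)$-linear and commute with Betti realization.

\begin{defi}
A \emph{standard} (resp.\ \emph{costandard}) \emph{flag} of $F\in\DTM(X)$ expresses $F$ as a finite iterated extension of objects $\Delta_w(n)$ (resp.\ $\nabla_w(n)$). We call $F$ \emph{tilting} if it has both.
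\end{defi}

The motive $\uHom(\Delta_x,\nabla_y)$ is $\Z$ for $x=y$ and zero otherwise. So $\uHom(F,F')$ is a Tate lattice for tilting motives $F$ and $F'$.

\begin{lemm}\label{lem:tiltred}
Let $F\in\DTM(X)$ be such that all $\uHom(\Delta_x,F)$ are compact. If $\red F$ is isomorphic to the reduction of a tilting motive, then $F$ is tilting.
\end{lemm}

\begin{proof}
By Lemma~\ref{lem:reduction}, the costalks $\uHom(\Delta_x,F)$ are Tate lattices, almost all zero. The localization triangles give a costandard flag, so $F$ is compact. Then the $\uHom(F,\nabla_x)$ are compact, hence Tate lattices, which gives a standard flag.
\end{proof}

\subsection{Motives on the multiplicative group}
Let $p\colon\Gm\to\Spec\Z$ be the structure map and $\epsilon$ the unit section. Let $j_0\colon\Gm\to\A^1$ be the inclusion, with closed complement $i_0$. Let $\cL\in\DTM(\Gm)$ be the image of $\Z$ under the right adjoint of $\epsilon^*\colon\DTM(\Gm)\to\DTM(\Z)$. Since $\epsilon^*p^*=\mathrm{id}$, we have $p_*\cL=\Z$. This gives a map $\Z\to\cL$.

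\begin{lemm}\label{lem:Gm}\hfill
\begin{enumerate}
\item For $M\in\DTM(\Gm)$ we have $p_*M\cong i_0^*j_{0*}M\cong p_!M[1]$ and $(j_{0*}M)_\B\cong j_{0*}M_\B$. Moreover, $C_c(\A^1,j_{0*}M)=0$.
\item The complex $L=\cL_\B$ is a local system. Its monodromy $t$ is locally unipotent, and $t-1$ is surjective with kernel $\Z$.
\item Let $M\in\DTM(\Gm)_\Q$ be an iterated extension of finitely many $\Q(n)$. The logarithm of the monodromy of $M_\B$ is the realization of a morphism $\epsilon^*M(1)\to\epsilon^*M$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The isomorphisms are induced by natural maps between colimit-preserving functors, so we may assume $M=\Z$. Then $j_{0*}\Z$ is the cone of the Gysin map $i_{0*}\Z(-1)[-2]\to\Z_{\A^1}$, and everything follows from homotopy invariance.

(2) The cohomology sheaves of $L$ are locally unipotent local systems, and $\mathrm R\Gamma(\C^\times,L)=\Z$ by (1). A nonzero locally unipotent local system has nonzero invariants. Hence $L$ is concentrated in degree $0$, with invariants $\Z$ and no coinvariants.

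(3) This is the usual monodromy operator, cf.~\cite[\S3.6]{Ayo1}. Let $\Q\to\mathcal K\to\Q(-1)$ be the Kummer extension on $\Gm$ and put $\cL'=\colim_n\Sym^n\mathcal K$. Then $p_*\cL'=\Q$. There are an augmentation $\epsilon^*\cL'\to\Q$ and a derivation $\partial\colon\cL'\to\cL'(-1)$. The natural map $p_*(M\otimes\cL')\to\epsilon^*M$ is an isomorphism, since it is one for $M=\Q$. Transport $\partial$ along it. In the Betti realization, $\cL'$ is $\Q[x]$ with monodromy $x\mapsto x+1$, and $\partial=d/dx$. If $M_\B$ has monodromy $e^N$, the invariants of $M_\B\otimes\Q[x]$ are the elements $e^{-xN}m$. So $\partial$ induces $-N$.
\end{proof}

\subsection{Wall-crossing functors}
Fix $s$ and let $H=\SL_2$ act as in Synopsis~\ref{syn:flag}. For $K\in\DM(H)$ and a motive $F$ on an $H$-scheme, put $K*F=\mathrm{act}_!(K\boxtimes F)$. Let $\DTM(H)'\subset\DM(H)$ be generated by $\Z_H$ and $\Z_{B_H}$. On $\PP^1=H/B_H$ we write $\Z_\pt$ for the skyscraper on the closed cell, and $\Delta_\circ$, $\nabla_\circ$ for the standard and costandard object of the open cell.

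\begin{lemm}\label{lem:rankone}
Let $K\in\DTM(H)'$ and $?\in\{!,*\}$. For $F$ in the category generated by $\Z_{\PP^1}$ and $\Z_\pt$,
\[K*k_?g^*F\cong k_?g^*(K*F).\]
If $\iota\colon Z\to X_J$ is an $H$-stable locally closed union of cells, then $K*\iota_?\Z\cong C_c(H,K)\otimes\iota_?\Z$.
\end{lemm}

\begin{proof}
For $?=!$ this is base change. For $?=*$, base change gives the formulas after restriction to $O$, respectively $Z$. It remains to see that the left sides are $*$-extensions. This property is stable under colimits, so we may assume that $K$ is the constant sheaf on $H'\in\{H,B_H\}$ and that $F$ is $\Z_{\PP^1}$ or $\Z_\pt$. We must then compute $\Z_{H'}*\iota_*\Z_Z$, where $\iota\colon Z\to X_J$ is $H$-stable or is the cell $X_w$.

If $Z$ is $H'$-stable, smooth base change and the automorphism $(h,x)\mapsto(h,hx)$ show that the result is $C_c(H',\Z)\otimes\iota_*\Z$. In the remaining case $H'=H$ and $Z=X_w$. Factor the action map as
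\[H\times X_J\xrightarrow{\ q\ }H\times^{B_H}X_J\xrightarrow{\ m\ }X_J ,\]
and let $\kappa\colon O\to H\times^{B_H}X_J$ be the inclusion. By smooth base change, $\Z_H\boxtimes\iota_*\Z=q^*\kappa_*\Z$. The map $q$ is a composite of an $\A^1$-bundle and a $\Gm$-torsor. Hence $q_!q^*\kappa_*\Z=\kappa_*\Z\otimes q_!\Z$ is an extension of twists and shifts of $\kappa_*\Z$. Since $m$ is proper, $m_!\kappa_*=k_*$.
\end{proof}

Let $a$ and $c$ be the upper left and lower left matrix entries on $H$. The function $c$ is smooth. Let $i\colon B_H=\{c=0\}\to H$ be the inclusion and $j$ its open complement. Define objects of $\DTM(H)'$ by
\[\cD=j_!c^*\cL[4],\quad\cN=j_*c^*\cL[4],\quad\cU=i_*a^*\cL[3],\quad\cU'=i_*a^*(\cL/\Z)[3].\]
By Lemma~\ref{lem:Gm}(1) and smooth base change, $i^*j_*c^*\cL=\Z$. This gives a triangle $i_*\Z[3]\to\cD\to\cN$.

\begin{defi}
Let $\Xi$ be the pushout of $\cD\leftarrow i_*\Z[3]\to\cU$. It sits in triangles
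\begin{equation}\label{eq:Xi}
\cD\to\Xi\to\cU',\qquad\cU\to\Xi\to\cN .
\end{equation}
The \emph{wall-crossing functor} is $\Theta_s=\Xi*-$. For $\uw=(s_1,\dots,s_n)$ put $T_\uw=\Theta_{s_n}\cdots\Theta_{s_1}\Delta_e$.
\end{defi}

\begin{prop}\label{prop:tilting}
The functor $\Theta_s$ preserves tilting motives on $X$ and on $X_J$. Up to twists, $\Delta_x$ and $\nabla_x$ each occur $n_\uw(x^{-1})$ times in the flags of $T_\uw$. The $T_\uw$ generate $\DTM(X)$.
\end{prop}

\begin{proof}
Let $\pr\colon H\to\PP^1$ be the projection, so that $K*\Z_\pt=\pr_!K$. The fibers of $\pr$ are $\Gm\times\A^1$, with $\Gm$-coordinate $c$ over the open cell and $a$ over the closed one. By Lemma~\ref{lem:Gm}(1), $p_!\cL=\Z[-1]$ and $p_!(\cL/\Z)=\Z(-1)[-1]$. Hence
\begin{equation}\label{eq:push}
\pr_!\cD=\Delta_\circ(-1),\quad\pr_!\cN=\nabla_\circ(-1),\quad\pr_!\cU=\Z_\pt(-1),\quad\pr_!\cU'=\Z_\pt(-2).
\end{equation}
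For the second formula one also needs that $\pr_!\cN$ is a $*$-extension. This holds because $\cN$ lies in the category generated by $\pr^*\nabla_\circ$, and $\pr_!\pr^*\nabla_\circ$ is an extension of twists and shifts of $\nabla_\circ$.

By \eqref{eq:Xi}, $T_\circ=\pr_!\Xi$ is tilting, and each of its flags involves each cell once. The first triangle shows that $C_c(H,\Xi)$ is an extension of shifts of $\Z(-2)$. The second shows that it is an extension of shifts of $\Z(-1)$. So its identity map vanishes, and $C_c(H,\Xi)=0$. By Lemma~\ref{lem:rankone}, $\Theta_s$ kills $\Z_{\PP^1}$, as well as the standard and costandard objects of $H$-stable cells. It therefore sends $\Delta_\circ$, $\nabla_\circ$ and $\Z_\pt$ to twists of $T_\circ$.

Let $sw>w$. By Lemma~\ref{lem:rankone} again, $\Theta_s\Delta_w$ and $\Theta_s\Delta_{sw}$ are twists of $k_!g^*T_\circ[\ell(w)]$. This object has a standard flag involving $\Delta_w$ and $\Delta_{sw}$ once each. Likewise $\Theta_s\nabla_w$ and $\Theta_s\nabla_{sw}$ are twists of $k_*g^*T_\circ[\ell(w)]$, which has the analogous costandard flag. This proves the first two claims. If $\uw$ is a reduced word for $x^{-1}$, the flag of $T_\uw$ involves $\Delta_x$ once and otherwise only shorter elements. So the $T_\uw$ generate.
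\end{proof}

\subsection{The Whittaker functor}
Let $\Omega\subset X$ be the open locus where the coordinate of $v_\rho$ is invertible. Normalize this coordinate to $1$, and let $\varphi\colon\Omega\to\A^1$ be the sum over $s$ of the coordinates of the vectors $f_sv_\rho$ of weight $\rho-\alpha_s$. Let $\mathcal J$ be the $*$-extension of $\Z$ from $\A^1\setminus\{1\}$ to $\A^1$. Put
\[\V(F)=C_c(\Omega,F\otimes\varphi^*\mathcal J).\]
This is the Whittaker functional of \cite{BY}, cf.~\cite{LNY}, with $\mathcal J$ in place of an Artin--Schreier sheaf as in the Kirillov model \cite[\S1.6]{Gai}.

\begin{prop}\label{prop:V}\hfill
\begin{enumerate}
\item We have $\V(\Delta_w)\cong\Z$ for all $w$. If $F$ has a standard flag, then $\V(F)$, $\V(\cD*F)$ and $\V(\cN*F)$ are Tate lattices.
\item On Bruhat-constructible perverse sheaves on $X^\an$ with coefficients in a field $\Bbbk$, the functor $\V$ is exact, and it is faithful on tilting objects.
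\end{enumerate}
\end{prop}

\begin{proof}
The lower triangular unipotent subgroup $\A^1\subset H$ preserves $\Omega$, and $\varphi$ is equivariant for translation. So $\Omega\cong\A^1\times\varphi^{-1}(0)$. Since $C_c(\A^1,\mathcal J)=0$, the functor $\V$ kills every object that is equivariant for $H$, for any $s$.

(1) Clearly $\V(\Delta_e)=\Z$. Let $sw>w$ and $K\in\DTM(H)'$. By Lemma~\ref{lem:rankone}, $\V$ kills $k_!\Z_O$ and $K*k_!\Z_O$. The localization triangle on $O$ gives $\V(\Delta_{sw})\cong\V(\Delta_w)$ and $\V(K*\Delta_{sw})\cong\V(K*\Delta_w)$. By \eqref{eq:push}, $\cD*\Delta_w=\Delta_{sw}(-1)$, while $\cN*\Delta_w$ is an extension of $\Delta_w(-2)$ by a twist and shift of $k_!\Z_O$. The claims follow.

(2) For $w\ne e$ the sheaf $\IC_w$ is $H$-equivariant for some $s$, so $\V(\IC_w)=0$. As $\V(\IC_e)=\Bbbk$, the functor $\V$ is exact. Next we use an argument from \cite{BBM}. For $w\neq e$ we can write $\IC_w=\pi_s^*P[1]$ with $P$ perverse, for some $s$. Then
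\[\Hom(\IC_w,\Delta_x)=\Hom(P[1],\pi_{s*}\Delta_x)=0,\]
because $\pi_{s*}\Delta_x$ is a standard perverse sheaf placed in degree $0$ or $1$. Thus every nonzero subobject of a tilting sheaf contains $\IC_e$. In particular, $\V$ does not kill the image of a nonzero map between tilting sheaves.
\end{proof}

\section{Koszul duality}

In this section we let the $K$-theory of $Z_\uw$ act on $T_\uw$, prove a motivic Struktursatz, and deduce Theorem~\ref{intro:A}. In Sections~\ref{sec:action} and~\ref{sec:struktur} we use the symbols $\Xi,\cU,\cU',\Theta_s,\V$ also for their Betti realizations.

\subsection{The action of $K$-theory}\label{sec:action}
Let $q\colon\widetilde X\to X$ be the $\Gm$-torsor pulled back from $V_\rho\setminus0\to\PP(V_\rho)$. The groups $T$ and $H$ act on it, so $\Theta_s$ is defined on $\widetilde X$ too. It commutes with $q^*$ and $q_!$.

By Lemma~\ref{lem:Gm}(2), $t-1$ induces an isomorphism $L/\Z\cong L$. Let $\eta$ be the endomorphism $\Xi\to\cU'\cong\cU\to\Xi$ of the Betti realization of $\Xi$.

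\begin{lemm}\label{lem:monodromy}\hfill
\begin{enumerate}
\item For Bruhat-constructible $F$ on $X^\an$ there is a natural isomorphism $\cU*F\cong F$.
\item For $T$-monodromic $F$ on $X^\an$ or $\widetilde X^\an$ and $f\in R$, we have
\[\mu_{\Theta_sF}(f)=\Theta_s\mu_F(sf)+\eta\circ\Theta_s\mu_F\Big(\frac{f-sf}{e^{\alpha_s^\vee}-1}\Big).\]
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The complex $\cU*F$ is the $!$-pushforward of $a^*L\otimes F'[3]$ along $B_H^\an\times X^\an\to X^\an$, where $F'$ is the pullback of $F$ along $(b,x)\mapsto b^{-1}x$. This complex is locally constant along $B_H^\an\cong S^1\times\mathbf R^3$. Hence $\cU*F$ is the $*$-pushforward of $a^*L\otimes F'$. Restricting to $b=1$ and applying the counit $\epsilon^*L\to\Z$ gives a map $\cU*F\to F$. It is an isomorphism for $F=\Delta_w$, hence in general.

(2) An endomorphism of $\Xi$ is determined by its restrictions along $j$ and $i$. Indeed, since $\cN$ is a $*$-extension, an endomorphism vanishing on the open part factors as $\Xi\to\cU'\to\cU\to\Xi$. If it also vanishes on $i^*\Xi=\cU'$, the middle map is a $t$-linear map $L/\Z\to\Z$, and this is zero because $t-1$ is surjective on $L$.

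Write endomorphisms as pairs of such restrictions. Then $\eta=(0,t-1)$. Right translation by $\mathrm{diag}(z,z^{-1})$ scales $a$ and $c$ by $z$, so its monodromy is $t:=(t,t)$. Let $\lambda\in Y$ and $n=\langle\alpha_s,\lambda\rangle$. Conjugation by $\lambda(z)$ fixes $a$ and scales $c$ by $z^{-n}$, so its monodromy is
\[(t^{-n},1)=t^{-n}+\eta\,\frac{1-t^{-n}}{t-1}.\]
The action map is equivariant for $(h,x)\mapsto(\lambda(z)h\lambda(z)^{-1},\lambda(z)x)$. Hence $\mu_{\Theta_sF}(e^\lambda)=(t^{-n},1)*\mu_F(e^\lambda)$. The action map is also invariant under $(h,x)\mapsto(h\alpha_s^\vee(z)^{-1},\alpha_s^\vee(z)x)$. Hence $t*F=\Theta_s\mu_F(e^{\alpha_s^\vee})$. Together these give the formula for $f=e^\lambda$.
\end{proof}

In particular, $\mu_{\Theta_sF}$ and $\Theta_s\mu_F$ agree on $R^s$. So if a commutative $R$-algebra $C$ acts on $F$, extending $\mu_F$, then $R\otimes_{R^s}C$ acts on $\Theta_sF$, extending $\mu_{\Theta_sF}$. By \eqref{eq:KBS}, the ring $K_\uw$ acts on $(T_\uw)_\B$.

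\begin{prop}\label{prop:motivicaction}
This action is the realization of a morphism $\bK_\uw\to\uEnd(T_\uw)$ of algebras in $\TL$.
\end{prop}

\begin{proof}
Let $F$ be a tilting motive and $\lambda\in Y$. Pull $F$ back to $\Gm\times X$ along the projection and along the action of $\lambda$. This gives two tilting motives $F_0$, $F_\lambda$ over the base $S=\Gm$. The motive $M=\uHom(F_0,F_\lambda)\in\DTM(\Gm)$ is an iterated extension of objects $\Z(n)$. By Lemma~\ref{lem:basechange}, $\epsilon^*M=\uEnd(F)$, and $M_\B$ is the local system with fibers $\Hom(F_\B,\lambda(z)^*F_\B)$. Its monodromy is composition with $\mu(e^\lambda)$. Apply Lemma~\ref{lem:Gm}(3) and evaluate on the identity of $F$. We find that $\log\mu(e^\lambda)$ is the realization of a rational morphism $F(1)\to F$.

Apply this to $F=T_{(s_1,\dots,s_m)}$ and then apply $\Theta_{s_n}\cdots\Theta_{s_{m+1}}$. Thus the logarithm of $e^\lambda$ in any factor of \eqref{eq:KBS} acts by a rational morphism $T_\uw(1)\to T_\uw$. Under the Chern character, these logarithms are first Chern classes which generate $H_\uw\otimes\Q$. So every element of $\HH^{2m}(Z_\uw,\Q)$ acts by a rational morphism $T_\uw(m)\to T_\uw$. Now use Proposition~\ref{prop:lattices}.
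\end{proof}

\subsection{The Struktursatz}\label{sec:struktur}

\begin{prop}\label{prop:free}
The $K_\uw$-module $\V(T_\uw)_\B$ is free of rank one.
\end{prop}

\begin{proof}
We use induction, the empty word being clear. Put $C=K_\uw$, $C'=R\otimes_{R^s}C$, $M=\V(T_\uw)_\B$ and $M'=\V(\Theta_sT_\uw)_\B$. By Lemma~\ref{lem:monodromy}(2), the element $e^{\varpi_s}\otimes e^{-s\varpi_s}-1\in C'$ acts as $\eta$, and we denote it by $\eta$ too. Then
\[C'=C\oplus C\eta,\qquad\eta^2=(e^{\alpha_s^\vee}-1)\eta ,\]
where $e^{\alpha_s^\vee}$ is taken in $C$. By \eqref{eq:Xi}, Proposition~\ref{prop:V}(1) and Lemma~\ref{lem:monodromy}(1), the action of $\eta$ on $M'$ factors $C$-linearly as
\[M'\twoheadrightarrow M\hookrightarrow M',\]
and the second map has torsion-free cokernel. Lift a generator $m\in M$ to $m'\in M'$. The lattices $C'$ and $M'$ have the same rank. It suffices to show that $C'\to M'$, $x\mapsto xm'$, is injective modulo each prime $p$.

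The ring $C'/p$ is Artinian and local. If the kernel is nonzero, it contains a nonzero element $x+y\eta$ of the socle, with $x,y\in C/p$. This element is killed by $e^{\alpha_s^\vee}-1$, and so is $y$. It is also killed by $\eta$, which forces $x=0$. But $y\eta m'$ is the image of $ym\ne0$ under the injection $M/p\to M'/p$, a contradiction.
\end{proof}

For finite $W$ the next statement is immediate, as $K^0(X^\vee)$ is generated by line bundles. In general we use a one-parameter deformation.

\begin{prop}\label{prop:central}
Every morphism $(T_\uv)_\B\to(T_\uw)_\B$ commutes with the action of $K^0(X^\vee)$.
\end{prop}

\begin{proof}
We may work with rational coefficients, and we omit the subscript $\B$. A $\Q[u^{\pm1}]$-module $M$ is a local system on the fiber $\C^\times v_\rho\subset\widetilde X^\an$, on which $T$ acts through $\rho$. Put $\widetilde T_\uw(M)=\Theta_{s_n}\cdots\Theta_{s_1}M$. By Lemma~\ref{lem:monodromy}(2) and \eqref{eq:KBS}, the ring $\widetilde K_\uw$ acts on it, naturally in $M$. The subring $R[u^{\pm1}]$ acts by the monodromy of $T\times\Gm$.

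Let $\widetilde T_\uw=\widetilde T_\uw(L\otimes\Q)$. On complexes that are locally constant along the fibers of $q$, we have $q_*=q_![1]$. Therefore
\[\widetilde T_\uw(\Q)=q^*T_\uw,\qquad q_*\widetilde T_\uw=T_\uw ,\]
compatibly with the actions of $\widetilde K_\uw\to K_\uw$. It follows that $\RHom(\widetilde T_\uv(\Q),\widetilde T_\uw)=\Hom(T_\uv,T_\uw)$ is concentrated in degree $0$.

The module $L\otimes\Q$ is the union of the kernels $L_m$ of $(u-1)^m$, and $L_m/L_{m-1}=\Q$. So the complexes $\RHom(\widetilde T_\uv(L_m),\widetilde T_\uw)$ are concentrated in degree $0$ and have surjective transition maps. Their limit $P=\RHom(\widetilde T_\uv,\widetilde T_\uw)$ is thus a $\Q[[u-1]]$-module in degree $0$. From $L/\Z\cong L$ we get an exact sequence
\[0\longrightarrow P\xrightarrow{\ u-1\ }P\longrightarrow\Hom(T_\uv,T_\uw)\longrightarrow0 .\]
In particular, $P$ is torsion-free over $\Q[u^{\pm1}]$.

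Let $z\in K^0(X')$ and lift it to $\tilde z\in K^0_{S^1}(X')$. The fixed points of $S^1$ are indexed by elements $x\in W$, and $L_\lambda$ restricts at $x$ to $u^{\langle x^{-1}\rho,\lambda\rangle}$. These are pairwise distinct characters of $Y$. By the localization theorem and the linear independence of characters, there is a nonzero $f\in\Z[u^{\pm1}]$ such that $f\tilde z$ lies in the image of $R[u^{\pm1}]$. Monodromy commutes with every $\phi\in P$, so $f\cdot(\tilde z\phi-\phi\tilde z)=0$. Hence $\tilde z\phi=\phi\tilde z$. Since $P$ surjects onto $\Hom(T_\uv,T_\uw)$, we are done.
\end{proof}

Let $M$ be a $\bK_\uv$-module and $N$ a $\bK_\uw$-module in $\TL$. The $X^\vee$-linear maps form a submotive of $(M^\vee\otimes N)_\Q$, namely the kernel of a morphism in $\MTM(\Z)_\Q$. Intersecting with $\Hom(M_\B,N_\B)$ gives a Tate lattice $\uHom_{X^\vee}(M,N)$, by Proposition~\ref{prop:lattices}. For example, $\bE(\uv,\uw)=\uHom_{X^\vee}(\bK_\uv,\bK_\uw)$.

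\begin{theo}\label{thm:struktur}
The functor $\V$ induces isomorphisms of Tate lattices
\[\uHom(T_\uv,T_\uw)\cong\uHom_{X^\vee}(\V T_\uv,\V T_\uw).\]
\end{theo}

\begin{proof}
By Propositions~\ref{prop:motivicaction} and~\ref{prop:central}, $\V$ gives a morphism from the left side to the right side. By Proposition~\ref{prop:lattices} it suffices to show that it is bijective on Betti lattices. It is injective modulo every prime by Proposition~\ref{prop:V}(2). The source has rank $d(\uv,\uw)$ by Proposition~\ref{prop:tilting}. So does the target, by Proposition~\ref{prop:free} and Theorem~\ref{thm:erw}.
\end{proof}

\subsection{The main theorem}
A Betti generator of $\V T_\uw$ need not be motivic. We now show that one may nevertheless replace $\V T_\uw$ by $\bK_\uw$.

\begin{theo}\label{thm:main}
There are tilting motives $\cT_\uw$ which generate $\DTM(X)$, and isomorphisms $\uHom(\cT_\uv,\cT_\uw)\cong\bE(\uv,\uw)$ compatible with composition. The reductions of $\cT_\uw$ and $T_\uw$ agree up to a twist. For all $S$ and $\Lambda$ there is a $\DTM(S)_\Lambda$-linear equivalence
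\[\DTM(X_S)_\Lambda\cong\Mod_\bE(\DTM(S)_\Lambda).\]
\end{theo}

\begin{proof}
Let $\cC$ be the $\TL$-enriched category with two objects $\V T_\uw$ and $\bK_\uw$ for each word, and with mapping objects $\uHom_{X^\vee}$. Let $\cC_0$ be the full subcategory on the $\V T_\uw$. By Theorem~\ref{thm:struktur} and Proposition~\ref{prop:tilting},
\[\DTM(X)\cong\Mod_{\cC_0}(\DTM(\Z)).\]
Define $\cT_\uw$ to be the $\cC_0$-module $\cC(-,\bK_\uw)$. Composition in $\cC$ gives maps
\begin{equation}\label{eq:compare}
\bE(\uv,\uw)\longrightarrow\uHom(\cT_\uv,\cT_\uw),
\end{equation}
which form an enriched functor.

We claim that $M=\V T_\uw$ and $\bK_\uw$ are isomorphic up to a shift of grading in the reduced category $\red\cC$. Let $I$ be the augmentation ideal of $(\bK_\uw)_\Q$. It is generated by a sum of copies of $\Q(1)$, and $I^n=F^n(\bK_\uw)_\Q$. By Proposition~\ref{prop:free}, $M_\Q/IM_\Q\cong\Q(d)$ for some $d$. Then $I^nM_\Q/I^{n+1}M_\Q$ is a sum of copies of $\Q(d+n)$, so $I^nM_\Q=F^{d+n}M_\Q$. Therefore a generator of $M_\B$ defines a $K_\uw$-linear isomorphism $K_\uw\to M_\B$ which carries $F^n$ onto $F^{d+n}$. This map and its inverse are $X^\vee$-linear. By Lemma~\ref{lem:reduction}(2), their leading terms are mutually inverse morphisms in $\red\cC$, of degrees $d$ and $-d$. This proves the claim.

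It follows that $\red\cT_\uw\cong\red T_\uw(-d)$. It also follows that the reduced maps
\[\red\bE(\uv,\uw)\to\uHom(\red\cT_\uv,\red\cT_\uw)\]
are isomorphisms, since the analogous maps for objects of $\cC_0$ are.

The objects $\uHom(T_\uv,\cT_\uw)=\cC(\V T_\uv,\bK_\uw)$ are compact. Each $\Delta_x$ lies in the thick subcategory spanned by the twists of the $T_\uv$, so $\uHom(\Delta_x,\cT_\uw)$ is compact. By Lemma~\ref{lem:tiltred}, $\cT_\uw$ is tilting. Its flags have the same multiplicities as those of $T_\uw$, so the $\cT_\uw$ generate. Now \eqref{eq:compare} is a map of compact objects whose reduction is an isomorphism. By Lemma~\ref{lem:reduction}(1) it is an isomorphism. The last assertion follows from Morita theory and Lemma~\ref{lem:basechange}.
\end{proof}

\begin{coro}\label{cor:special}\hfill
\begin{enumerate}
\item The category of compact objects in $\DTMr(X_S)_\Lambda$ is equivalent to the category of bounded complexes of graded Soergel modules for $X^\vee$, that is, of summands of finite sums of shifts of the $\HH^*(X^\vee,\Lambda)$-modules $H_\uw\otimes\Lambda$.
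\item The category of Bruhat-constructible complexes on $X^\an$ with perfect stalks over $\Lambda$ is equivalent to the category of perfect modules over $\bE_\B\otimes\Lambda$.
\item An element $\sigma\in\Gamma$ acts on $\Hom((\cT_\uv)_\B,(\cT_\uw)_\B)\otimes\Z_\ell\subset\Hom(K_\uv,K_\uw)\otimes\Z_\ell$ by conjugation with $\psi^{\chi_\ell(\sigma)}$.
\end{enumerate}
\end{coro}

\begin{proof}
Apply to Theorem~\ref{thm:main} the reduction functor together with Lemma~\ref{lem:redE}, the Betti realization together with Lemma~\ref{lem:basechange}, and the \'etale realization, respectively.
\end{proof}

For a field $\Lambda$, Theorem~\ref{thm:erw} identifies the Soergel modules in (1) with even parity sheaves on $X^\vee$. So (1) is graded Koszul duality, in every characteristic.

\section{Unreducing reduced motives}

In this section we prove Theorem~\ref{intro:B}. We first give a criterion valid for all Kac--Moody groups and then evaluate it in finite and affine type.

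\subsection{The criterion}

\begin{lemm}\label{lem:Pi}
For a prime $p$, the following are equivalent:
\begin{enumerate}
\item $p\notin\Pi$;
\item $x^p=0$ for all $\uw$ and all $x\in\HH^2(Z_\uw,\F_p)$;
\item $\ch(K_\uw)\otimes\Z_{(p)}=H_\uw\otimes\Z_{(p)}$ for all $\uw$;
\item $[L_\lambda]^p=1$ in $K_\uw/p$ for all $\uw$ and $\lambda$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1)$\Rightarrow$(2): The group $\HH^2(Z_\uw)$ is spanned by pullbacks of classes on $X^\vee$ along the maps $Z_\uw\to Z_{(s_1,\dots,s_m)}\to X^\vee$.

(2)$\Rightarrow$(3): Let $I\subset H_\uw\otimes\Z_{(p)}$ be the ideal of elements of positive degree. As $H_\uw$ is generated in degree $2$, we have $z^p\in pI$ for all $z\in I$. Iterating $z\mapsto z^p/p$ shows that $z^n/n!\in I$ for all $n\ge1$. So the Chern characters of line bundles are $p$-integral, which gives one inclusion. It is an equality on associated graded groups.

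(3)$\Rightarrow$(4): We have $\ch(L_\lambda^p)-1=\sum_{n\ge1}p^nc_1(L_\lambda)^n/n!$, and $p^n/n!\in p\Z_{(p)}$.

(4)$\Rightarrow$(1): The element $([L_\lambda]-1)^p\in K_\uw/p$ is zero, and its image in $\gr^p$ is $c_1(L_\lambda)^p$. The map $\HH^*(X^\vee,\F_p)\to\prod_\uw\HH^*(Z_\uw,\F_p)$ is injective.
\end{proof}

\begin{theo}\label{thm:criterion}
If all primes in $\Pi$ are invertible in $\Lambda$, then for every $S$ there is a $\DTM(S)_\Lambda$-linear equivalence
\[\DTM(X_S)_\Lambda\cong\DTMr(X_S)_\Lambda\otimes_{\grMod_\Lambda}\DTM(S)_\Lambda ,\]
compatible with reduction. Conversely, if such an equivalence exists for $S=\Spec\Z$, compatible with reduction or not, then all primes in $\Pi$ are invertible in $\Lambda$.
\end{theo}

\begin{proof}
Let $\Z'\subset\Q$ be obtained by inverting the primes in $\Pi$. By Lemma~\ref{lem:Pi}(3), $\bE(\uv,\uw)_\B\otimes\Z'$ is a graded lattice in the split motive $\bE(\uv,\uw)_\Q$. By Proposition~\ref{prop:lattices}, the identity of $\bE_\Q$ is then an isomorphism
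\[\bE\cong\spl(\red\bE)\]
of categories enriched in $\TL\otimes\Z'$. The latter is a full subcategory of $\DTM(\Z)_{\Z'}$ with discrete mapping spaces, so no higher coherences are needed. Now apply Theorem~\ref{thm:main} and extend scalars.

Conversely, assume that an equivalence exists and that $p$ is not invertible in $\Lambda$. Extending scalars, we may assume that $\Lambda=\Bbbk$ is a field of characteristic $p$. Choose $\sigma\in\Gamma$ with $\chi_p(\sigma)=1+p$. It is a monoidal automorphism of the \'etale realization $\DTM(\Z)_\Bbbk\to\Mod_\Bbbk$. Thus it induces an autoequivalence of $\mathcal M\otimes_{\DTM(\Z)_\Bbbk}\Mod_\Bbbk$, naturally in the module $\mathcal M$. Since $\sigma$ acts trivially on $\mu_p$, its restriction along $\spl$ is trivial. Hence this autoequivalence is isomorphic to the identity whenever $\mathcal M$ is extended from $\grMod_\Bbbk$.

For $\mathcal M=\DTM(X)_\Bbbk$ we get the category of modules over $\bE_\B\otimes\Bbbk$. By Corollary~\ref{cor:special}(3), the autoequivalence comes from the automorphism of $\bE_\B\otimes\Bbbk$ given by conjugation with $\psi^{1+p}$. This automorphism is therefore inner, and it fixes central elements. Multiplication by $[L_\lambda]$ is central and is sent to multiplication by $[L_\lambda]^{1+p}$. So $[L_\lambda]^p=1$ in each $K_\uw/p$, and $p\notin\Pi$ by Lemma~\ref{lem:Pi}.
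\end{proof}

\begin{prop}\label{prop:partial}
The first assertion of Theorem~\ref{thm:criterion} also holds for $X_J$.
\end{prop}

\begin{proof}
The functor $\pi_*=\pi_{J*}$ commutes with the $\Theta_s$, so $\pi_*T_\uw$ is tilting. The same holds for $\pi_*\cT_\uw$, by Lemma~\ref{lem:tiltred} applied on $X_J$. These objects generate $\DTM(X_J)$ and span a $\TL$-enriched category $\bE_J$. We claim that $\bE\to\bE_J$ is surjective on Betti lattices. Then $\bE_J$ is rationally split and its lattices are graded over $\Z'$, so the preceding proof applies.

We check the claim with field coefficients, for two tilting sheaves $F$, $F'$ among the $(\cT_\uw)_\B$. Let $x$ be minimal in $xW_J$. The standard and costandard objects on $X_J$ are $\Delta^J_x=\pi_*\Delta_x$ and $\nabla^J_x=\pi_*\nabla_x$. The fiber of $\pi^*\Delta_x^J\to\Delta_x$ is an extension of the $\Delta_{xy}[-\ell(y)]$ for $e\ne y\in W_J$, and these have no nonzero maps to $F'$. Hence
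\[\Hom(\Delta_x,F')\to\Hom(\Delta^J_x,\pi_*F')\quad\text{and dually}\quad\Hom(F,\nabla_x)\to\Hom(\pi_*F,\nabla_x^J)\]
are surjective. Let $P_x$ be the realization of $T_\uw$ for a reduced word of $x^{-1}$. Maps $\Delta_x\to F'$ extend to $P_x$, and maps $F\to\nabla_x$ lift to $P_x$.

The stratification induces a filtration of $\Hom(\pi_*F,\pi_*F')$ with graded pieces
\[\Hom(\pi_*F,\nabla^J_x)\otimes\Hom(\Delta^J_x,\pi_*F').\]
A tensor $f\otimes f'$ is represented by the composite $\pi_*F\to\pi_*P_x\to\pi_*F'$ of any lift of $f$ and any extension of $f'$, cf.~\cite{AST}. We have just seen that both can be chosen in the image of $\pi_*$.
\end{proof}

\subsection{Finite and affine flag varieties}

\begin{prop}\label{prop:coxeter}
Let $G$ be a split simple simply connected group with Coxeter number $h$. For the flag variety and for the affine flag variety of $G$, the set $\Pi$ consists of the primes $p<h$.
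\end{prop}

\begin{proof}
Let first $X=G/B$. The ring $K^0(X^\vee)$ is generated by line bundles and its Euler pairing is perfect \cite{KK}. Weyl's dimension formula reads
\[\chi(X^\vee,L_\lambda^{-1})=\prod_{\beta>0}\frac{\langle\beta,\lambda\rangle+\mathrm{ht}\,\beta}{\mathrm{ht}\,\beta},\]
where $\beta$ runs over the positive roots of $G$. Their heights take exactly the values $1,\dots,h-1$.

If $p\ge h$, this is a polynomial in $\lambda$ with $p$-integral coefficients. So $[L_\nu]^p-1$ pairs to $0$ modulo $p$ with every line bundle. It therefore vanishes modulo $p$, and Lemma~\ref{lem:Pi}(4) holds.

If $p<h$, choose $\beta$ of height $p$ and $\nu\in Y$ with $\langle\beta,\nu\rangle=-1$. Then $\chi(L_\nu^{-p})=0$, whereas $\chi(\mathcal O)=1$. The Euler characteristics are the same on a Bott--Samelson resolution of $X^\vee$. So Lemma~\ref{lem:Pi}(4) fails.

Now let $X$ be the affine flag variety. The Bott--Samelson varieties of the finite case occur among the $Z_\uw$, so $\Pi$ contains all $p<h$. Let $p\ge h$. By \cite{BS},
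\[H_\uw=\Z[x_1,\dots,x_n]\Big/\Big(x_m^2+\sum_{l<m}c_{lm}x_lx_m\Big)_{1\le m\le n},\]
where $c_{lm}$ is the Cartan integer of the pair $(s_l,s_m)$. The Bott--Samelson varieties of $X^\an$ have the same presentation with the transposed Cartan matrix. The affine Cartan matrix has a symmetrizer with entries $1$ and the lacing number of $G$, which is less than $h$. Rescaling the $x_m$ by these entries identifies the two rings modulo $p$. By Lemma~\ref{lem:Pi}(2), it suffices to show that $p$-th powers vanish on $\HH^2(X^\an,\F_p)$.

Let $G_c$ be the compact form of $G$ and $T_c$ a maximal torus. Then $X^\an$ is homotopy equivalent to $\Omega G_c\times G_c/T_c$ \cite{PS}. The factor $G_c/T_c$ is covered by the finite case for the dual group. By Serre and Kumpel \cite{Ser,Kpl}, $G_c$ is $p$-locally a product of odd spheres for $p\ge h$. So $\HH^*(\Omega G_c,\F_p)$ is a tensor product of divided power algebras, in which $p$-th powers of elements of positive degree vanish.
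\end{proof}

\begin{exam}
For $G=\SL_2$ we get $\Pi=\emptyset$, so \eqref{eq:question} holds integrally, even on the affine flag variety. For $G=\SL_3$ we get $\Pi=\{2\}$. Here $\bK(Z_{(s,t)})$ contains the Kummer extension of $-1$, since $Z_{(s,t)}$ is the blow-up of $\C\PP^2$ in a point. For $E_8$, one has to invert all primes up to $29$.
\end{exam}

\end{document}
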